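\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OO{\mathbb{O}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cZ{\mathcal{Z}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fl{\mathfrak{l}}
\def\fa{\mathfrak{a}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\Aut{\operatorname{Aut}}
\def\Bun{\operatorname{Bun}}
\def\Gr{\operatorname{Gr}}
\def\Pic{\operatorname{Pic}}
\def\Res{\operatorname{Res}}

\title{Minimal Nilpotent Orbits and del Pezzo Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
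\maketitle

\section*{Introduction}

Let $G$ be the simply connected complex group of type $E_r$, $r=6,7,8$, with Lie algebra $\fg$ and Coxeter number $h=12,18,30$. Let $X$ be a smooth del Pezzo surface of degree $d=9-r$. The roots and the Weyl group of $G$ can be read off from the cohomology of $X$, and Friedman and Morgan \cite{FM} constructed a tautological bundle on $X$ for a conformal form of $G$. That bundle reduces to a maximal torus, however, and it does not make $G$ act on any moduli space attached to $X$. In this paper we find such an action.

Consider the del Pezzo threefolds $Y$ which have $X$ as a hyperplane section. The affine threefolds $M=Y-X$ are the negative weight deformations of the cone over $X$, and they are parametrized by an affine space $B$ of dimension $h-1$. A smooth $M$ has an intermediate Jacobian $J(M)$, also of dimension $h-1$, which is an extension of $J(Y)$ by a torus of rank $r$. We show that these intermediate Jacobians, with their theta divisors removed, fit together into a dense open subset of the minimal nilpotent orbit $\OO\subset\fg$. More precisely, $X$ determines a flat Lagrangian fibration
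$$\mu\colon\overline\OO\to B,\qquad\text{with}\qquad \mu^{-1}(b)\cong J(M_b)-\Theta$$
whenever $M_b$ is smooth. Its action variables are the periods of the holomorphic $3$-form on $M_b$, and the root coordinates on $\fg$ are quotients of theta functions. The full statement is Theorem~\ref{main}.

For $r=6$, the surface $X$ is a cubic surface and $Y$ is a cubic threefold. The orbit $\OO$ has dimension $22$, and $\mu$ consists of eleven Poisson commuting polynomials: six linear, four quadratic and one cubic. A smooth level set, divided by the maximal torus, is the complement of the theta divisor in the Clemens--Griffiths Jacobian $J(Y)$. As $X$ varies, every smooth cubic threefold occurs. For $r=7$ and $8$ we obtain in the same way all smooth quartic double solids and all smooth double Veronese cones. The quadratic equations of $\overline\OO$ then become analogues of Fay's trisecant identity, which we discuss in Section 7.

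The motivation comes from string theory. Morrison and Vafa \cite{MV}, Morrison and Seiberg \cite{MS}, and Douglas, Katz and Vafa \cite{DKV} argued that collapsing $X$ inside a Calabi--Yau threefold is dual to shrinking a $G$-instanton. The Higgs branch of the resulting singularity is built from its deformations and their intermediate Jacobians, and it should therefore be the centered one-instanton moduli space $\overline\OO$. The evidence consists of the agreement of dimensions and of further physical dualities, as in \cite{CSW}. Theorem~\ref{main} proves a holomorphic symplectic form of this prediction. It makes no statement about the hyperk\"ahler metric.

Several ingredients of the proof are known. Donagi and Markman \cite{DM} showed that intermediate Jacobians of compact Calabi--Yau threefolds form integrable systems, and certain noncompact examples were identified with Hitchin systems in \cite{DDP}. The description of $G$-bundles on elliptic surfaces by del Pezzo fibrations and Prym varieties is due to Friedman, Morgan and Witten \cite{FMW1} and to Donagi; see \cite{DG}. Its relation to intermediate Jacobians is treated in \cite{Kanev} and \cite{CD}. Section 6 adapts these ideas to a framed and integral setting. The closest earlier work is that of Nekrasov and Pestun \cite{NP}, where the threefolds $M_b$ arise as Seiberg--Witten geometries and the phase space consists of instantons on the product of $\C$ with an elliptic curve. We also use Atiyah's description of instantons as rational curves in a loop group \cite{Atiyah}, and our Hamiltonians are related to those of \cite{HM}. What is new, as far as we know, is the integrable system on $\overline\OO$ itself, its independence of the elliptic curve, its flatness, and the exact determination of its fibers over all smooth threefolds.

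Some questions remain:
\begin{enumerate}
\item Does $\mu$ quantize to a commutative subalgebra of $U(\fg)$ modulo the Joseph ideal?
\item What happens to $\mu$ when $X$ acquires rational double points?
\item Is $\mu^{-1}(0)$ irreducible, and is it a torus bundle over a moduli space of sheaves on $X$, at least birationally?
\end{enumerate}

\section{The threefolds and their intermediate Jacobians}

Fix a maximal torus $T\subset G$, with Lie algebra $\fh$, coroot lattice $\Lambda$, Weyl group $W$ and adjoint form $T_{\rm ad}$. We normalize the invariant form on $\fg$ by $(\alpha,\alpha)=2$ and identify roots with coroots. We also fix a marking, that is, an identification of $\Lambda$ with $K_X^\perp\subset H^2(X;\Z)$ which reverses the sign of the form. The closure $\overline\OO=\OO\cup\{0\}$ is Cohen--Macaulay of dimension $2h-2$, and $\OO$ carries the Kirillov--Kostant symplectic form. Signs which depend only on conventions will be ignored.

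Write $X=\{F=0\}\subset\PP(1,n_1,n_2,n_3)$, where $(n_1,n_2,n_3)$ is $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$, and $F$ has degree $N=n_1+n_2+n_3$. Let $R$ be the graded polynomial ring in the four variables. We fix $F$ and a volume form $dx$ on $\C^4$. Call a substitution \textsl{lower} if it adds to each variable a polynomial of smaller degree. The lower substitutions form a unipotent group $U$, which preserves $dx$.

\begin{lemma}\label{normal}
Let $\Phi$ be a weighted form of degree $N$ in any number of variables, killed by no nonzero derivation of negative degree. Let $P$ be the space of polynomials of degree $<N$, and let $P'$ be a graded complement in $P$ to the Jacobian ideal. Then the action map $U\times(\Phi+P')\to\Phi+P$ is an isomorphism.
\end{lemma}
\begin{proof}
This is an equivariant map of affine spaces on which $\C^*$ acts with positive weights. By hypothesis its differential at the fixed point is bijective.
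\end{proof}

The lemma applies to $F$, whose partial derivatives form a regular sequence. Put $B=(F+R_{<N})/U$. This is a graded affine space, in which the coefficient of a monomial of degree $N-k$ has weight $k$. For $b\in B$, let $F_b$ be the representative given by Lemma~\ref{normal}, and set
$$M_b=\{F_b=0\}\subset\C^4,\qquad \Omega=\Res\,(dx/F_b).$$
The closure $Y_b=M_b\cup X$ in $\PP(1,1,n_1,n_2,n_3)$ is smooth along $X$. Every smooth del Pezzo threefold with hyperplane section $X$ is of this form.

Suppose that $M_b$ is smooth. It is diffeomorphic to the Milnor fiber of $F$, so it is $2$-connected. By the residue calculus of Griffiths and Steenbrink \cite{Steenbrink}, applied to $Y_b$ and to $X$, differentiating $\Omega$ gives an isomorphism $T_bB\cong F^2H^3(M_b)$. The intermediate Jacobian of $M_b$ is therefore
$$J(M_b)=T_b^*B\Big/\Big\{\frac1{2\pi i}\,d\!\int_\gamma\Omega\ :\ \gamma\in H_3(M_b;\Z)\Big\}.$$
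Tubes over cycles in $X$ give an exact sequence $0\to\Lambda^*\to H_3(M_b)\to H_3(Y_b)\to0$, and hence an extension of algebraic groups
$$1\to T_{\rm ad}\to J(M_b)\to J(Y_b)\to0.$$
By \cite{Carlson}, the line bundle on $J(Y_b)$ attached to a character $\lambda\in\Lambda$ of $T_{\rm ad}$ corresponds, under the principal polarization, to the Abel--Jacobi image $u_\lambda$ of the $1$-cycle $\lambda$. So if $\theta$ is the theta function of $J(Y_b)$, we may regard $\theta(u+u_\lambda)/\theta(u)$ as a rational function of weight $\lambda$ on $J(M_b)$.

\begin{theorem}\label{main}
There is a homogeneous $T$-invariant morphism $\mu\colon\overline\OO\to B$, canonically attached to $F$, $dx$ and the marking, such that:
\begin{enumerate}
\item[\rm (i)] $\mu$ is flat and surjective, and its components Poisson commute.
\end{enumerate}
For every $b$ such that $M_b$ is smooth, the following also hold.
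\begin{enumerate}
\item[\rm (ii)] $\mu$ is smooth along $\mu^{-1}(b)$, and there is an isomorphism of varieties $\mu^{-1}(b)\cong J(M_b)-\Theta$, where $\Theta$ is the preimage of the theta divisor of $J(Y_b)$.
\item[\rm (iii)] Under this isomorphism $T$ acts by translation through $T_{\rm ad}$. For a function $H$ on $B$, the Hamiltonian vector field of $H\circ\mu$ is the invariant vector field $dH\in T_b^*B$.
\item[\rm (iv)] On $\mu^{-1}(b)$ the Cartan component of $e\in\OO$ is constant, and the root coordinates are $e_\alpha=c_\alpha\,\theta(u+u_\alpha)/\theta(u)$ for some constants $c_\alpha$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the paper. We construct $\mu$ from a hyperplane section of $X$, prove that the choice of section does not matter, and then study the fibers.

\section{Some results on bundles over a hyperplane section}

Let $v\in R_1$ be nonzero, and suppose that the curve $E=\{v=0\}\subset X$ is smooth, or irreducible with one node. Take $v$ as one of the variables and let $f(x_1,x_2,x_3)=F|_{v=0}$. Inspection of the three cases shows that Lemma~\ref{normal} applies to $f$. Let $A$ be the resulting graded affine space of polynomials $f+\sum_{i=0}^rt_im_i$. The weights $g_i$ of the $t_i$ are the marks of the affine Dynkin diagram, so $\sum g_i=h$.

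After adding multiples of $v$ to the $x_j$, we have $F=f+\sum t_i^0v^{g_i}m_i$. Let $\widetilde B\cong\C^h$ be the space of polynomial maps $t\colon\C\to A$ with $t_i(v)=t_i^0v^{g_i}+\text{lower terms}$.

\begin{lemma}\label{Btilde}
The map $\widetilde B\to B$, $t\mapsto f+\sum t_i(v)m_i$, is the quotient by the translations of $v$, and these act freely. In particular $\dim B=h-1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{normal} to $f$, with $v$ as a parameter. The isomorphism there is polynomial and homogeneous, so $\widetilde B$ is the quotient of $F+R_{<N}$ by the lower substitutions fixing $v$. These form a normal subgroup of $U$ whose quotient is the group of translations of $v$, and $U$ acts freely.
\end{proof}

Now assume that $E$ is smooth, and choose an origin $p_0$ with $\cO_E(dp_0)\cong K_X^{-1}|E$. We shall use the following known results.

\smallskip
\noindent\textbf{(A) Periods} (\cite{Lo2}, \cite{Merindol}; see \cite[\S2]{FMW2}). For $t\in A-\{0\}$, the closure $X_t$ of $\{f+\sum t_im_i=0\}$ is a del Pezzo surface with at worst rational double points, whose curve at infinity is $E$. Restriction of line bundles from its minimal resolution to $E$ defines a period point $\tau(t)$. This gives an isomorphism from $(A-\{0\})/\C^*$ to $(E\otimes\Lambda)/W$, which is the moduli space of semistable $G$-bundles on $E$. The roots trivial on $\tau(t)$ form the root system of the singularities of $X_t$.

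Let $\omega$ be the residue $2$-form on $X_t-E$, normalized by $\Omega=dv\wedge\omega$. Its residue $d\zeta$ along $E$ is independent of $t$. If $X_t$ is smooth, the tube map gives an exact sequence
\begin{equation}\label{tube}
0\to H_1(E)\to H_2(X_t-E)\to\Lambda\to0.
\end{equation}
For $\lambda\in H_2(X_t-E)$, the number $\frac1{2\pi i}\int_\lambda\omega$ is a lift to $\C$ of the point $(\lambda,\tau(t))\in E$. For the tube over a $1$-cycle, it is the integral of $d\zeta$ over that cycle.

\smallskip
\noindent\textbf{(B) Theta functions.} For a smooth projective curve $C$, the group $\Pic\Bun_G(C)$ has a generator $\cL_C$ which pulls back to $\cO(1)$ on the affine Grassmannian \cite{Faltings}. Its class is $\int_Cc_2$, where $c_2$ generates $H^4(BG;\Z)$. The bundle $\cL_{\PP^1}$ has a section $\sigma$ which vanishes exactly at the nontrivial bundles. By \cite{Lo1} and \cite{Davis}, there are sections $\chi_i$ of $\cL_E^{g_i}$ whose common zeroes are the unstable bundles, and such that
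$$\chi=(\chi_i)\colon\Bun_G(E)\to[A/\C^*]$$
induces the isomorphism in (A). All of this holds in families of elliptic curves.

The unstable locus has codimension at least two, so $\chi$ is determined by the induced map of coarse moduli spaces. Hence $\chi$ is invariant under translations of $E$. For the same reason, changing $p_0$ only composes $\chi$ with the twist by a torsor under the center of $G$.

\smallskip
\noindent\textbf{(C) Local structure} (Luna's slice theorem; compare \cite{LN}). Let $\xi'$ be a $T$-bundle of degree zero on $E$, and let $L$ be its automorphism group as a $G$-bundle. Then $L$ is reductive, and the roots of its Lie algebra $\fl$ are those trivial on $\xi'$. Over an analytic neighborhood of the class of $\xi'$, the stack of semistable bundles is isomorphic to the part of $[\fl/L]$ over a neighborhood of $0\in\fl/\!/L$.

The space $\fl/\!/L^0$ is smooth, and it is \'etale in codimension one over the moduli space. It is therefore a chart of the well-formed orbifold $[(A-\{0\})/\C^*]$, with group $L/L^0$. In this chart $\chi$ is the adjoint quotient.

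\smallskip
Let $\xi$ be the $T$-bundle given by the period point of the marked pair $(X,E)$. It is the normalized restriction of the tautological bundle \cite[Theorem 4.1]{FM}. We call $v$ \textsl{general} if $E$ is smooth and $t^0$ has trivial stabilizer in $\C^*$. A nontrivial stabilizer gives an automorphism of $X$ fixing $E$ pointwise, so the second condition excludes only finitely many curves. For general $v$, we have $\Aut\xi=T$ by (C).

\section{Hecke modifications}

Let $\Gr=G((\zeta))/G[[\zeta]]$, embedded in the projective space of the basic representation of the loop group.

\begin{lemma}\label{lines}
The maps $\PP^1\to\Gr$ of degree one which send $\infty$ to the base point are exactly the maps
$$v\mapsto\exp\frac{e}{(v-c)\zeta},\qquad e\in\OO,\ c\in\C.$$
An element of $G[[\zeta]]$ congruent to $1$ modulo $\zeta$ changes only $c$.
\end{lemma}
\begin{proof}
After translation by $G[[\zeta]]$, a line through the base point contains a second fixed point of the maximal torus of the Kac--Moody group. It is then invariant under that torus, and so is the closure of a root orbit $\exp(\fg_\alpha\zeta^{-n})$. This curve has degree $n$. Thus the lines through the base point are the $G[[\zeta]]$-translates of the curves with $n=1$. An element congruent to $1$ fixes the tangent vector $e/\zeta$. It therefore preserves the corresponding line and acts on it by a translation of $v$.
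\end{proof}

Let $S=E\times\PP^1$, with $v$ as coordinate on the second factor. We write $\infty$ also for the divisor $E\times\{\infty\}$, so that $K_S=\cO(-2\infty)$. A \textsl{framed bundle} is a $G$-bundle on $S$ together with an isomorphism of its restriction to $\infty$ with $\xi$. Fix a local trivialization of the $T$-bundle $\xi$. Let $\cP(p,c,e)$ be the framed bundle obtained by modifying the pullback of $\xi$ along $\{p\}\times\PP^1$ by the line
$$a=\exp\frac{e}{(v-c)(\zeta-p)}.$$
It has $c_2=1$.

\begin{lemma}\label{charge}
\begin{enumerate}
\item[\rm (i)] A framed bundle $\cP$ with $c_2=1$ is of the form $\cP(p,c,e)$ if and only if it is trivial on some $\{z\}\times\PP^1$. The triple $(p,c,e)$ is then unique, and varies holomorphically in families.
\item[\rm (ii)] For $\cP=\cP(p,c,e)$, the Kodaira--Spencer map from the space of $(\delta p,\delta c,\delta e)$ to $H^1(S;\ad\cP(-\infty))$ is an isomorphism. Both spaces have dimension $2h$.
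\end{enumerate}
\end{lemma}
\begin{proof}
(i) The section $\sigma$ pulls back to a section of a line bundle of degree one on $E$. If this section is not zero, it vanishes at a single point $p$. Over $E-\{p\}$ the framing then extends uniquely to an isomorphism of $\cP$ with the pullback of $\xi$. So $\cP$ is given by a based map $\PP^1\to\Gr$ of degree $c_2=1$, and Lemma~\ref{lines} applies. This argument works in families, and the converse is clear.

(ii) The sheaf $\ad\cP(-\infty)$ has no sections on $(E-\{p\})\times\PP^1$. Hence $H^0=0$, Serre duality gives $H^2=0$, and Riemann--Roch gives $h^1=c_2(\ad\cP)=2h$. It also follows that the coboundary map from principal parts along $\{p\}\times\PP^1$ to $H^1$ is injective. The Kodaira--Spencer class is the coboundary of the principal part $\delta a\cdot a^{-1}$. Taking $p=c=0$, we have
\begin{equation}\label{expand}
\delta a\cdot a^{-1}=v^{-1}\big(\delta e\,\zeta^{-1}+\delta p\cdot e\,\zeta^{-2}\big)+O(v^{-2}).
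\end{equation}
If $\delta e=\delta p=0$, then $\delta a\cdot a^{-1}=\delta c\cdot e/(v^2\zeta)$. So the Kodaira--Spencer map is injective, and hence bijective.
\end{proof}

Trivialize the fiber of $\cL_E$ at $\xi$ so that $\chi(\xi)=t^0$. There are finitely many ways to do so, and only one if $v$ is general. View $\cP(p,c,e)$ as a family of bundles on $E$. Then $\cL_E$ pulls back to $\cO_{\PP^1}(1)$, and the $\chi_i$ become polynomials $t_i(v)$ with leading terms $t_i^0v^{g_i}$. We define $\mu_v(e)$ to be the image of this point $t\in\widetilde B$ in $B$.

The bundle $\cO(1)$ is trivial on the big cell of $\Gr$. Pulling back by $e\mapsto\exp(e/\zeta)$ thus turns $\chi_i$ into a regular function on $\overline\OO$, and for $c=0$ we have $t_i(v)=v^{g_i}\chi_i(e/v)$. Hence $\mu_v\colon\overline\OO\to B$ is a homogeneous morphism. It is $T$-invariant because $T$ acts on $\xi$.

Suppose that $v$ is general. By Lemmas~\ref{Btilde} and \ref{lines}, $\mu_v$ does not depend on $c$ or on the local trivialization. By (B), it does not depend on $p$ or $p_0$. Multiplying $v$ by a constant divides $d\zeta$ by the same constant, which leaves $e/(v\zeta)$ unchanged. Thus $\mu_v$ depends only on the curve $E$.

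\section{Independence of the hyperplane section}

\begin{theorem}\label{indep}
The morphism $\mu=\mu_v$ is the same for all general $v$.
\end{theorem}
\begin{proof}
The map $\mu_v$ depends holomorphically on $F$ and $v$, so we may assume that $X$ is general. Then, outside a set of codimension two in $|-K_X|$, every curve is smooth or irreducible with one node. Now $v\mapsto\mu_v$ is a holomorphic function on a Zariski open subset of this projective space, with values in the finite-dimensional space of homogeneous maps $\overline\OO\to B$. It is enough to prove that it is locally bounded outside codimension two. Near a smooth curve it is one of finitely many holomorphic branches, and so is bounded.

Suppose then that $v_n\to v_0$, that $E_0=\{v_0=0\}$ is nodal, and that $\mu_{v_n}$ is unbounded. By homogeneity, after passing to a subsequence, there are $e_n\to0$ with
$$b_n=\mu_{v_n}(e_n)\to b\neq0.$$
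We make the Hecke modifications at points $p_n$ converging to a smooth point of $E_0$. For suitable $c_n$, the level surface $\{v_n=s\}$ of $M_{b_n}$ has the period point of the modification of $\xi_n$ by $\exp\big(e_n/((s-c_n)(\zeta-p_n))\big)$. We may assume that $c_n$ converges in $\PP^1$. Choose a small disk of values of $s$, away from this limit, over which the level surfaces $\{v_0=s\}$ of $M_b$ are smooth.

The adjoint bundles of the $\xi_n$ converge to the $T_{\rm ad}$-bundle $\xi_0$ given by restriction, $\Lambda\to\Pic^0E_0$. No root is trivial on $\xi_0$, by \cite[Lemma 3.3]{FM}, so the root line bundles have no cohomology. The reduction to $T_{\rm ad}$ therefore extends uniquely to every small deformation of the curve $E_0$ and its adjoint bundle. Since $e_n/(s-c_n)\to0$, the period points of the modified bundles converge to that of $\xi_0$. Thus the level surfaces of $M_b$ over our disk have a constant restriction map $\Lambda\to\Pic^0E_0$.

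The canonical bundles of these surfaces also have constant restriction to $E_0$. By continuity, so do all of their line bundles. Each surface is recovered from these restrictions by embedding $E_0$ in $\PP^2$ and blowing up $r$ points. The surfaces are thus isomorphic by maps which are the identity on $E_0$. Passing to anticanonical rings, we see that the path $t(s)$ in $A$ which represents $b$ lies in the closure of a single $\C^*$-orbit. So $t_i(s)=\kappa(s)^{g_i}t_i^0$ for some function $\kappa$.

As $X$ is smooth at the node of $E_0$, we have $t_i^0\neq0$ for some $i$ with $g_i=1$. Hence $\kappa(s)=s+\text{const}$. This says that $b=0$, a contradiction.
\end{proof}

\section{The fiber over the cone}

\begin{proposition}\label{flat}
We have $\dim\mu^{-1}(0)=h-1$, and $\mu$ is flat and surjective.
\end{proposition}
\begin{proof}
The argument is modeled on Mumford's treatment of zero-cycles on a surface \cite{Mumford}. Fix a general $v$, and let $Z\subset\OO$ be a smooth irreducible subvariety with $\mu(Z)=0$. For $e\in Z$, choose $c$ so that the path of $\cP(p_0,c,e)$ is $t_i=t_i^0v^{g_i}$. By (C), all fibers over $v\neq0$ are isomorphic to $\xi$. Over $(\PP^1-\{0\})\times Z$, the family is thus the twist of $\xi$ by a $T$-torsor. The framing trivializes this torsor at $\infty$, and the trivialization extends uniquely along the affine line $\PP^1-\{0\}$.

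Our bundles are therefore also modifications of $\xi$ along $E\times\{0\}$. As such they are classified by a morphism $E\times Z\to\xi\times^T\Gr'$ over $E$, where $\Gr'=G((v))/G[[v]]$. The generic point maps into a single Iwahori orbit. Let $\Sigma$ be a Bott--Samelson resolution of its closure, and let $\cZ=\xi\times^T\Sigma$. The rational map $E\times Z\dashrightarrow\cZ$ is defined outside codimension two, so it becomes a morphism after we shrink $Z$.

Small translations of $E$ lift to $\xi$. Applying them, we obtain a family of pairwise nonisomorphic framed bundles over a manifold $Z'$ of dimension $\dim Z+1$. It is pulled back, by a map $E\times Z'\to\cZ$ over $E$, from the universal framed bundle $\mathcal Q$ on $\cZ\times\PP^1$.

Serre duality gives a nondegenerate skew form on $H^1(S;\ad\cP(-\infty))$. Its pullback to $Z'$ is the cup square of the Kodaira--Spencer class. That class comes from the relative Atiyah class of $\mathcal Q$, which lies in $H^1(\ad\mathcal Q(-\infty)\otimes\Omega^1_{\cZ/E})$. The square of the Atiyah class lies in
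$$H^2\big(\cZ\times\PP^1;\Omega^2_{\cZ/E}(-2\infty)\big)=H^1(\cZ;\Omega^2_{\cZ/E}).$$
This group vanishes, because $\Sigma$ is an iterated $\PP^1$-bundle and so $H^0(\Sigma;\Omega^2)=H^1(\Sigma;\Omega^2)=0$. By Lemma~\ref{charge}, a general tangent space of $Z'$ is then an isotropic subspace of a symplectic space of dimension $2h$. Hence $\dim Z\leq h-1$.

By homogeneity and semicontinuity, every nonempty fiber of $\mu$ has dimension $h-1$. Since $\overline\OO$ is Cohen--Macaulay, $\mu$ is flat. Its image is open, is stable under $\C^*$ and contains $0$, so it is all of $B$.
\end{proof}

\section{The fibers over smooth threefolds}

Fix $b$ such that $M=M_b$ is smooth. Theorem~\ref{indep} allows us to adapt $v$ to $b$.

\begin{lemma}\label{nocone}
There is a general $v$ for which $b$ is represented by a path $t\in\widetilde B$ which does not meet $0\in A$.
\end{lemma}
\begin{proof}
It suffices to show that a hyperplane section of $M$ which is a cone over a smooth curve is isolated among such sections. Choose coordinates in which the section is $v=0$ and $F_b=f(x)+v\,k(v,x)$. Smoothness of $M$ gives $k(0)\neq0$. The nearby sections are $v=\ell(x)$ with $\deg\ell\leq1$, and to first order their equations are $f+\ell\,k(0,x)$.

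The tangent space at $f$ to the locus of cones is spanned by forms of degree $N$ and multiples of the $\partial f/\partial x_j$. None of these has a term of degree less than two. But $\ell\,k(0,x)$ has such a term if $\ell\neq0$.
\end{proof}

Fix such $v$ and $t$. Let $v_1,\dots,v_n$ be the critical values of $v$ on $M$. Choose a regular value $v_*$, with level surface $M_*$, and disjoint arcs from $v_*$ to the $v_j$ and to $\infty$. Let $Q_j\subset H_2(M_*)$ be the lattice of cycles vanishing along the $j$th arc. It is the root lattice of the rational double points over $v_j$, and it embeds in $\Lambda$. Since $M$ is smooth, the local monodromy $w_j$ is a Coxeter element of $Q_j$. Since $M$ is $2$-connected, the homology sequence of $(M,M_*)$ is
\begin{equation}\label{thimble}
0\to H_3(M)\to\textstyle\bigoplus_jQ_j\to H_2(M_*)\to0.
\end{equation}

Let $\cN$ be the set of isomorphism classes of framed bundles $\cP$ such that each fiber $\cP_v$ is semistable with period point $\tau(t(v))$. For such a bundle, $\chi_i=\kappa^{g_i}t_i$ for a rational section $\kappa$ of $\cL_E(-\infty)$, because $t^0$ has trivial stabilizer. Neither the $\chi_i$ nor the $t_i$ have a common zero, so $\kappa$ has no zeroes or poles. Hence $c_2(\cP)=1$. It also follows that $\mu(e)=b$ if and only if $\cP(p_0,c,e)\in\cN$ for some $c$, and that this $c$ is unique. By Proposition~\ref{flat}, $\cN$ is not empty.

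\begin{lemma}\label{regular}
If $\cP\in\cN$, then every $\cP_v$ is regular. Any two members of $\cN$ are isomorphic locally over $\PP^1$, compatibly with their framings.
\end{lemma}
\begin{proof}
By (C), near $v_j$ the bundle is given by a holomorphic map $y(v)\in\fl$, with $y(v_j)$ nilpotent, and $\fl$ has root lattice $Q_j$. The discriminant of $y(v)$ vanishes at $v_j$ to order $\operatorname{rank}Q_j$. To see this, perturb $t$ so that it crosses the discriminant transversally at general points. The threefold stays smooth, and the crossings correspond to the critical points of a Morsification of $v$. Their number is the sum of the Milnor numbers.

Consider a simple factor of $\fl$, of rank $m$ and Coxeter number $h'$. Its discriminant has degree $mh'$. Its basic invariants have degree less than $h'$, except for one, $I$, of degree $h'$. All of them vanish at $v_j$. So the discriminant vanishes to order at least $m$, and equality forces $I(y(v))$ to have a simple zero. By the first paragraph, equality holds in every factor.

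Thus the gradient of $I$ is nonzero at the nilpotent element $y(v_j)$. This gradient has weight $2(h'-1)$ for a Jacobson--Morozov triple. Such a weight occurs only if all labels of the weighted Dynkin diagram are $2$, so $y(v_j)$ is regular. At the remaining points of $\PP^1$ we have $\fl=\fh$, and there is nothing to prove.

Two members of $\cN$ give the same map from a disk to $\fl/\!/L$. After conjugation by an element of $L$, they give the same map to $\fl/\!/L^0$. They are then locally conjugate by Kostant's theorem \cite{Kostant}. Near $\infty$ the framings can be matched because $\Aut\xi=T$.
\end{proof}

Let $\pi\colon S\to\PP^1$ be the projection, and put $\cA=\pi_*\Aut\cP$ and $\fa=\pi_*\ad\cP$ in the analytic topology. These sheaves are commutative, and therefore do not depend on $\cP\in\cN$. Away from the $v_j$, $\fa$ is the sheaf of holomorphic sections of the local system $\Lambda\otimes\C$, and $\cA=\exp\fa$. The centralizer in $L^0$ of a regular nilpotent element is the product of the center and a unipotent group. So near $v_j$, a section of $\cA$ is the product of a central element of $L^0$ and the exponential of a section of $\fa$.

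Write $\cA(-\infty)$ for the sections equal to $1$ at $\infty$. By Lemma~\ref{regular}, $\cN$ is a torsor under $\cG=H^1(\PP^1;\cA(-\infty))$. Put $V=H^1(\PP^1;\fa(-\infty))$. By regularity, $\fa^*=R^1\pi_*\ad\cP$ is the pullback of the tangent bundle of $[(A-\{0\})/\C^*]$. Thus there is an exact sequence
$$0\to\cO\to\textstyle\bigoplus_i\cO(g_i)\to\fa^*\to0,$$
which gives $H^0(\fa^*(-\infty))=T_t\widetilde B$. By Serre duality, $V=T_t^*\widetilde B$. Explicitly, let $D$ be a small disk about $\infty$, and let $D^*=D-\{\infty\}$. A cocycle $y\in\fa(D^*)$ acts by
$$\langle y,\delta t\rangle=\Res_\infty(y,\delta\tau)\,dv.$$
By Lemma~\ref{Btilde}, $T_b^*B\subset V$ is the annihilator of $t'=dt/dv$.

\begin{lemma}\label{lattice}
The map $\exp\colon V\to\cG$ is surjective. The inclusion $T_b^*B\subset V$ and the functional $\langle\,\cdot\,,t'\rangle$ induce an exact sequence
$$0\to J(M)\to\cG\to E\to0.$$
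Changing the framing by an element of $T$ is translation by its image in $T_{\rm ad}\subset J(M)$.
\end{lemma}
\begin{proof}
The cokernel of $\exp\colon\fa\to\cA$ has finite support. Its kernel is constructible, and so has no $H^2$ on $\C$. Hence $H^1(\C;\cA)=0$, and
$$\cG=\cA(D^*)\big/\big(\cA(\C)\cdot\cA(-\infty)(D)\big).$$

On the complement of the arcs, which is simply connected, write a section of $\cA(\C)$ as $\exp(2\pi i\ell)$. Near $v_j$, we have $\ell=\lambda_j+y_j$, where $y_j$ is a section of $\fa$ and $\lambda_j$ is flat with $(\lambda_j,Q_j)\subset\Z$. The jump of $\ell$ across the $j$th arc is therefore
$$q_j=(w_j-1)\lambda_j\in Q_j.$$
The jump across the arc to $\infty$ is $\sum q_j$, and it is the winding number of the section on $D^*$. Absorbing the $w_j$-invariant part of $\lambda_j$ into $y_j$, we may assume that $\lambda_j\in Q_j\otimes\Q$.

Every tuple $(q_j)$ occurs. Indeed, as $w_j$ is a Coxeter element, $w_j-1$ maps the weight lattice of $Q_j$ onto $Q_j$. So functions $\ell$ with these jumps exist locally. They form a torsor under $\fa$, and $H^1(\C;\fa)=0$. By (\ref{tube}) and (\ref{thimble}), every winding number in $\Lambda$ occurs, which proves that $\exp$ is surjective. Its kernel consists of the classes of $2\pi i\ell|D^*$ for which $\sum q_j=0$ in $\Lambda$.

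To evaluate such a class, deform $\partial D$ into loops $C_j$, based at $v_*$, around the arcs to the $v_j$. Since $\ell-\lambda_j$ is a holomorphic section of $\fa$ inside $C_j$,
\begin{equation}\label{pairing}
\langle2\pi i\ell,\delta t\rangle=\sum_j\int_{C_j}(\lambda_j,\delta\tau)\,dv=\frac1{2\pi i}\,\delta\!\int_\gamma\Omega.
\end{equation}
Here $\gamma$ is the rational $3$-chain swept out by the cycles $\lambda_j$ along the $C_j$, and the second equality follows from (A). The chain $\gamma$ represents $(q_j)\in H_3(M,M_*)$. By (\ref{tube}), its boundary $\sum q_j$ is the tube over a class $\epsilon\in H_1(E)$, and by (\ref{thimble}) every $\epsilon$ occurs. For $\delta t=t'$, the middle term of (\ref{pairing}) is
$$\frac1{2\pi i}\sum_j\int_{q_j}\omega=\int_\epsilon d\zeta.$$
This vanishes exactly when $\epsilon=0$, that is, when $\gamma\in H_3(M)$. The exact sequence follows.

A change of framing is the twist by the exponential of a constant cocycle $y\in\fh$. For $y=2\pi i\lambda$ with $\lambda\in\Lambda$, the corresponding functional is $\frac1{2\pi i}d\int\Omega$, where the integral is over the tube around $\lambda\subset X$. This proves the last statement.
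\end{proof}

The members of $\cN$ have no nontrivial framed automorphisms, since $H^0(\fa(-\infty))=0$ and an automorphism of finite order which is trivial at $\infty$ is trivial. Twisting by cocycles therefore gives a holomorphic universal bundle on $S\times\cN$. Its Kodaira--Spencer map is the Leray inclusion $V\subset H^1(S;\ad\cP(-\infty))$.

\begin{lemma}\label{flow}
Let $\cP(p,c,e)\in\cN$, let $\eta\in V$, and let $(\delta p,\delta c,\delta e)$ be the corresponding tangent vector. Then $\delta p=\langle\eta,t'\rangle$. If $\eta=dH$ for a function $H$ on $B$, then $\delta e$ is the Hamiltonian vector of $H\circ\mu$ at $e$.
\end{lemma}
\begin{proof}
Take $p=c=0$. We can write $\eta$ as a finite sum of evaluation functionals,
$$\langle\eta,\delta t\rangle=\sum_k(\phi_k,\delta\tau(s_k)),\qquad \phi_k\in H^0(E;\ad\cP_{s_k}),$$
where the $s_k\in\C^*$ are distinct regular values. View $\phi_k$ as a section of $\ad\xi$ with a pole at $p$. Near $p$, we have $\phi_k=\Ad(a(s_k))\psi_k$ with $\psi_k$ holomorphic. Serre duality on $E$ gives
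\begin{equation}\label{res}
\langle\eta,\delta t\rangle=\sum_k\Res_{\zeta=0}\big(\phi_k,\ \delta a\cdot a^{-1}(s_k)\big)\,d\zeta.
\end{equation}

For $e\in\OO$ we have $(\ad e)^2y=-2(e,y)e$ and $(\ad e)^3=0$. So $\phi_k$ has at most a double pole, with leading term $-s_k^{-2}(e,\psi_k(0))\,e\,\zeta^{-2}$. On the other hand, the variation $\delta t=t'$ has $\delta a\cdot a^{-1}=-e/(v^2\zeta)$, and then the $k$th term of (\ref{res}) is $-s_k^{-2}(e,\psi_k(0))$. Hence, for some $\rho\in\fg$,
\begin{equation}\label{polar}
\sum_k\phi_k=\langle\eta,t'\rangle\,e\,\zeta^{-2}+\rho\,\zeta^{-1}+O(1).
\end{equation}
For $x\in\fg$, the variation $[x,e]$ of $e$ has $\delta a\cdot a^{-1}=x-\Ad(a)x$, and then (\ref{res}) equals $(\rho,x)$. If $\eta=dH$, this says that $d(H\circ\mu)([x,e])=(\rho,x)$ for all $x$. In other words, $\rho$ is the Hamiltonian vector of $H\circ\mu$.

As a cohomology class, $\eta$ is the coboundary of the principal part $\sum\phi_k/(v-s_k)$ along the curves $E\times\{s_k\}$. The same formula defines a global meromorphic section $\Phi$ of $\ad\cP(-\infty)$, whose only other poles lie on $\{p\}\times\PP^1$. So, up to sign, $\eta$ is the coboundary of the principal part of $\Phi$ along $\{p\}\times\PP^1$. By the proof of Lemma~\ref{charge}(ii), this principal part is $\delta a\cdot a^{-1}$ for the tangent vector in the statement. Comparing coefficients of $v^{-1}$, and using (\ref{expand}) and (\ref{polar}), we get $\delta p=\langle\eta,t'\rangle$ and $\delta e=\rho$.
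\end{proof}

For every $\cP\in\cN$, the pullback of $\cL_{\PP^1}$ to $E$ is $\cO_E(p)$ for a unique point $p$. This defines a holomorphic map $p\colon\cN\to E$. Lemma~\ref{flow} computes its differential on a nonempty open set, and hence everywhere, as $\cN$ is connected. By Lemma~\ref{lattice}, $\cN_0=p^{-1}(p_0)$ is thus a torsor under $J(M)$.

On $E\times\cN_0$, the section $\sigma$ is the product of the canonical section of $\cO_E(p_0)$ and a section $\sigma_0$ of a line bundle on $\cN_0$. Since $\mu^{-1}(b)$ is not empty, $\sigma_0$ is not zero. Let $\Theta$ be its divisor.

\begin{proposition}\label{fiber}
The morphism $\mu$ is smooth along $\mu^{-1}(b)$, and $\cP(p_0,c,e)\mapsto e$ is a biholomorphism $\cN_0-\Theta\to\mu^{-1}(b)$. The components of $\mu$ Poisson commute.
\end{proposition}
\begin{proof}
The map is holomorphic and bijective by Lemma~\ref{charge}(i). It is also an immersion. For if $\delta e=0$, then $\delta c=0$ because $t$ is fixed, and so the Kodaira--Spencer class vanishes. By Lemma~\ref{flow}, the Hamiltonian vectors of the $h-1$ components of $\mu$ are therefore independent and tangent to the fiber. This proves the first two statements, and shows that the Poisson brackets vanish on $\mu^{-1}(b)$. The union of such fibers is dense in $\OO$.
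\end{proof}

\section{Theta functions}

\begin{lemma}\label{class}
The divisor $\Theta$ is the pullback of a theta divisor on the $J(Y_b)$-torsor $\cN_0/T$.
\end{lemma}
\begin{proof}
The divisor is $T$-invariant, so it descends. Pullback is injective on rational cohomology, and the principal polarization pulls back to the intersection form on $H_3(M)=H_1(\cN_0)$. It thus suffices to show that $[\Theta]$ is this form up to sign. The sign is then forced by effectivity.

By (B), $[\Theta]$ is the integral of $c_2$ of the universal bundle over $\{z\}\times\PP^1$. Let $\gamma,\gamma'\in H_3(M)$, and replace them by multiples for which the $\lambda_j$ in (\ref{pairing}) are integral. Then $\gamma$ is given by a $1$-cycle $\sum\lambda_j\otimes C_j$ on $\C-\{v_j\}$ with coefficients in the local system $\Lambda$. Let $\beta$ be a Poincar\'e dual closed $1$-form with compact support and values in $\Lambda\otimes\R$. Define $\beta'$ similarly.

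By (\ref{pairing}), the Dolbeault class of $2\pi i\beta^{0,1}$ in $V$ is the class of $\gamma$. So the real $2$-torus in $\cN_0$ spanned by $\gamma$ and $\gamma'$ is obtained by twisting one bundle by the flat torus bundles with connection forms $2\pi i(s\beta+s'\beta')$, for $s,s'\in\R/\Z$. The Chern form of this family of torus bundles is $ds\wedge\beta+ds'\wedge\beta'$. On torus bundles, $c_2=-\frac12(c_1,c_1)$. Hence
$$[\Theta](\gamma,\gamma')=\pm\int_{\PP^1}(\beta\wedge\beta').$$
The integral is the intersection number of the two cycles with coefficients in $\Lambda$, which is $\pm\gamma\cdot\gamma'$.
\end{proof}

\begin{lemma}\label{pole}
The map $e\colon\cN_0-\Theta\to\fg$ has at most a simple pole along $\Theta$.
\end{lemma}
\begin{proof}
Consider $G$-bundles on $\PP^1$ with a trivialization near $\infty$. If such a bundle is trivial, the given trivialization differs from a global one by $1+y/v+\cdots$, with $y\in\fg$. The product $\sigma y$ extends regularly across the nontrivial bundles. Indeed, by Birkhoff factorization, $\sigma$ and $\sigma y$ are matrix coefficients of the clutching loop in the basic representation, of energy $0$ and $1$ respectively.

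Locally on $\cN_0$, extend the framing to a trivialization of the universal bundle near $(p_0,\infty)$, and apply this remark on the lines $\{\zeta\}\times\PP^1$. Away from $\Theta$ we have $y=e/\zeta+O(1)$. Since $\sigma$ is a unit times $\zeta\sigma_0$, restriction of $\sigma y$ to $\zeta=0$ shows that $\sigma_0e$ is holomorphic.
\end{proof}

We can now finish the proof of Theorem~\ref{main}. Part (i) follows from Propositions~\ref{flat} and \ref{fiber}. By Lemma~\ref{class}, we can choose an origin in $\cN_0$ for which $\Theta=\{\theta=0\}$. By (\ref{expand}), the Cartan component of $e$ is the coefficient of $v^{-1}$ in $\tau(t(v))$, so it is constant on the fiber. The root coordinate $e_\alpha$ has weight $\alpha$ under $T$. By Lemma~\ref{pole}, it is therefore a section of the translate of $\cO(\Theta)$ by $u_\alpha$ on $J(Y_b)$. This line bundle has only one section up to scalars, which proves (iv). In particular, the biholomorphism of Proposition~\ref{fiber} is algebraic, which gives (ii). Part (iii) follows from Lemmas~\ref{lattice} and \ref{flow}. \qed

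\medskip
\noindent\textbf{Secant identities.} Let $\nu\in\Lambda$ satisfy $(\nu,\nu)=4$. It is a sum of two roots in exactly $m$ ways, up to order, where $m=4,5,7$ for $r=6,7,8$.

\begin{corollary}
Let $Y$ be a smooth cubic threefold, quartic double solid or double Veronese cone, and let $X$ be a smooth hyperplane section. Then the $m$ functions
$$\theta(u+u_\alpha)\,\theta(u+u_\beta),\qquad \alpha+\beta=\nu,$$
are linearly dependent. Equivalently, the $m$ points $\pm(u_\alpha-\frac12u_\nu)$ of the Kummer variety of $J(Y)$ lie in a linear space of dimension $m-2$.
\end{corollary}
\begin{proof}
The ideal of $\overline\OO$ contains the summand of $\operatorname{Sym}^2\fg$ of dimension $650$, $1539$ or $3875$, whose highest weight is conjugate to $\nu$. So there is a nontrivial linear relation on $\OO$ among the products $e_\alpha e_\beta$ with $\alpha+\beta=\nu$. For general $b$, no $e_\alpha$ vanishes identically on the fiber, and Theorem~\ref{main}(iv) gives the first statement. Linear dependence is a closed condition, so the statement holds whenever $Y_b$ is smooth. The second form follows from Riemann's addition formula.
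\end{proof}

For a cubic threefold, $J(Y)$ is a Prym variety, and the corollary agrees with the existence of quadrisecant planes for Prym varieties \cite{BD}. For $E_7$ and $E_8$, it gives five-term and seven-term identities on abelian varieties of dimension $10$ and $21$.

\end{document}
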